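\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Phase Retrieval and Spectral Clustering in High Dimensions]{Phase Retrieval, Spectral Clustering and Quantum Certification in High Dimensions}
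\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Grohs and Rathmair formulated the conjecture that phase retrieval is unstable exactly when the measurements fall into separate clusters. We prove both directions of a quantitative form of it for holomorphic sections of positive line bundles over complete K\"ahler manifolds with a lower Ricci bound. This covers the Gabor transform on $\R^d$, Cauchy wavelets, and random local measurements of qubits. The data are compared in $L^2$, the competing signal may be a mixed state of any rank, and the constants grow at most linearly in the dimension.

As a consequence, we determine up to polynomial equivalence how many copies are needed to certify an arbitrary pure quantum state by heterodyne detection or by measuring its qubits in Haar-random bases. Polynomially many copies suffice if and only if the Husimi function of the state has no superpolynomially narrow bottleneck.

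For the Gabor transform we also find the sharp dependence on the dimension. Up to logarithms, the connectivity of the spectrogram determines the stability of reconstruction within a factor $\sqrt d$, and this factor cannot be improved.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $\cH$ be a closed subspace of an $L^2$ space, for instance the range of the Gabor transform
$$
V_\varphi f(x,y)=\int_{\R^d}f(t)\varphi(t-x)e^{-2\pi i y\cdot t}\,dt,\qquad \varphi(t)=2^{d/4}e^{-\pi|t|^2}.
$$
In phase retrieval one observes $|F|$ and wants to find $F\in\cH$ up to a unimodular constant. When the elements of $\cH$ are holomorphic up to a fixed factor, uniqueness is elementary. Stability is the difficult question. For frames in infinite dimensions it never holds uniformly \cite{CCD,AG}, so one has to identify the signals at which it holds.

\subsection{Where Do Instabilities Come From?}
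If $F=F_1+F_2$ and the two summands live on nearly disjoint sets, then $F_1-F_2$ has nearly the same modulus as $F$. Grohs and Rathmair \cite[Conjecture 1.1]{GR} stated the informal conjecture that instability is equivalent to such a clustering of the measurements. For the Gabor transform they bounded the local stability constant in terms of the Cheeger constant of $|V_\varphi f|^p$, first for $d=1$ \cite{GR} and then for each fixed $d$ \cite{GRmulti}. Their estimates require $p<2$ and use a weighted Sobolev norm of the data.

\subsection{High Dimensions and Quantum States}
The same problem arises in quantum physics, with a large dimension. For a state $f$ of $d$ optical modes, $|V_\varphi f|^2$ is the \emph{Husimi function}, the density of the outcomes of heterodyne detection. If $n$ qubits are measured in independent random bases, as in classical shadow tomography \cite{HKP}, the outcome density is the squared modulus of a holomorphic section over $(\mathbb{CP}^1)^n$. To \emph{certify} a state is to decide from such outcomes whether a device has prepared it.

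This application makes three demands on a stability theorem. The data must be compared in $L^2$, since this is the Hellinger distance and it governs what samples can detect. The competitor must be allowed to be a mixed state, whose modulus is no longer that of a holomorphic function. Finally, the constants must be polynomial in the dimension, which arguments based on covering by balls do not provide.

\subsection{The Present Work}
We prove a theorem that meets all three demands. Connectedness is measured by the quantity that spectral clustering minimizes: the least Dirichlet energy, with respect to $|F|^2$, of a soft partition of prescribed variance.
\begin{quote}
\emph{For holomorphic measurements, stability and connectedness are polynomially equivalent, uniformly in the signal, in the measurement system and in the dimension.}
\end{quote}

\subsection{Consequences}
\begin{itemize}
\item We characterize the pure states that can be certified from polynomially many heterodyne measurements, or from polynomially many local Haar-random measurements (Theorem \ref{thm:cert}). No structure is assumed on the state.
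\item Gabor phase retrieval on $\R^d$ is Lipschitz stable in $L^2$ up to a logarithmic factor, with constant $C\sqrt d\,(1+h^{-1})$, where $h$ is the Cheeger constant of the spectrogram (Theorem \ref{thm:gabor}).
\item In high dimensions, two nearly disjoint components can be so finely interlaced that connectivity overestimates stability by a factor of about $\sqrt d$ (Theorem \ref{thm:sharp}).
\item The equivalence can also be used in reverse. The Husimi function of a gapped ground state of a local qubit Hamiltonian has no narrow bottleneck (Remark \ref{rem:gap}).
\end{itemize}

\section{Summary of the Results}

\subsection{Main Theorems}
Let $L$ be a Hermitian holomorphic line bundle over a connected complex manifold $M$ of complex dimension $n$. In a local frame the pointwise norm of a section is $|F|^2=|F_{\rm loc}|^2e^{-\phi}$.

\begin{definition}
We call $(M,L)$ a \emph{holomorphic measurement system} if $\phi_{j\bar k}=\partial_j\bar\partial_k\phi$ is a complete K\"ahler metric whose Ricci curvature satisfies
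$$
-\partial_j\bar\partial_k\log\det(\phi_{l\bar m})\ge-\kappa\,\phi_{j\bar k}\quad\text{for some }0\le\kappa<1 .
$$
We write $\cH$ for the space of holomorphic sections that are square integrable for the volume of this metric, and we assume $\dim\cH\ge2$.
\end{definition}

Constant factors in the volume play no role. The main examples are the following.
\begin{itemize}
\item \emph{The Gabor transform, or heterodyne detection.} Here $M=\C^d$, $\phi=\pi|z|^2$ and $\kappa=0$. The Bargmann transform $f\mapsto F$ is unitary from $L^2(\R^d)$ onto $\cH$, and $|F(x+iy)|=|V_\varphi f(x,-y)|$.
\item \emph{Cauchy wavelets} $\hat\psi(\xi)=\xi^ae^{-\xi}1_{\xi>0}$ with $a>1/2$, see \cite{MW}. Here $M$ is the upper half-plane, $\phi=-(2a+1)\log\operatorname{Im}z$ and $\kappa=2/(2a+1)$.
\item \emph{Qubits measured in independent Haar-random bases.} Here $M=(\mathbb{CP}^1)^n$, $\phi=\sum_j\log(1+|z_j|^2)$, $\kappa=0$ and $\cH\cong(\C^2)^{\otimes n}$.
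\item \emph{Fermions measured in a Haar-random orbital basis.} Here $M$ is a Grassmannian with its Pl\"ucker bundle, $\kappa=0$, $\cH\cong\bigwedge^k\C^m$ and $n=k(m-k)$.
\end{itemize}

A \emph{state} is a positive operator $\rho=\sum_kG_k\otimes G_k^*$ on $\cH$ with $\sum_k\|G_k\|^2=1$. Its Husimi function $Q_\rho=\sum_k|G_k|^2$ is a probability density. Unit vectors are identified with states of rank one. For a unit vector $F\in\cH$ we define the \emph{infidelity} and the \emph{data distance} by
$$
\cI(F,\rho):=1-\langle\rho F,F\rangle,\qquad \delta(F,\rho):=\big\||F|-\sqrt{Q_\rho}\big\|_{L^2(M)}\le\sqrt2 .
$$
For a unit vector $G$ we have $\delta(F,G)=\||F|-|G|\|$ and $\cI\le\inf_\alpha\|F-e^{i\alpha}G\|^2\le2\cI$.

\begin{definition}
Let $d\mu=|F|^2\,d\mathrm{vol}$, and for real $v$ put $\cE(v)=\int|\partial v|^2d\mu$. The \emph{connectivity profile} of $F$ is
$$
\Lambda_F(\eps):=\min\Big\{\eps,\ \inf\big\{\cE(v):\ v:M\to[0,1]\text{ locally Lipschitz},\ \Var_\mu v\ge\eps\big\}\Big\}.
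$$
\end{definition}

In the Gabor case $\cE(v)=\frac1{4\pi}\int|\nabla v|^2d\mu$. The profile is a way of recording the weak Poincar\'e inequalities of $\mu$ in the sense of \cite{RW}. It is small when $\mu$ has two clusters of substantial mass joined by a connection of small capacity. Indeed, if $v$ equals $0$ and $1$ on two sets of mass at least $\eps$, then $\Var_\mu v\ge\eps/2$. Conversely, if $\Var_\mu v\ge\eps$, then the values of $v$ differ by at least $\eps/2$ between two sets of mass at least $\eps/4$.

The function $\Lambda_F$ is nondecreasing. It is positive for $\eps>0$, by the Poincar\'e inequality on a smooth relatively compact subdomain of $\{F\ne0\}$ that carries mass $1-\eps/2$. Let $\lambda_F=\inf\cE(v)/\Var_\mu v$ be the spectral gap of $\mu$, and let $h_F$ be its Cheeger constant. Then
\begin{equation}\label{eq:cheeger}
\Lambda_F(\eps)\ge\eps\min\{1,\lambda_F\},\qquad \lambda_F\ge c\,h_F^2 ,
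\end{equation}
the second bound being Cheeger's inequality \cite{Cheeger}. Throughout, $c$ and $C$ denote positive \emph{absolute} constants.

\begin{theorem}\label{thm:main}
Let $F$ be a unit vector in a holomorphic measurement system of dimension $n$.
\begin{enumerate}
\item[(i)] For every state $\rho$, with $\cI=\cI(F,\rho)$ and $\delta=\delta(F,\rho)$,
$$
\Lambda_F(c\,\cI)\le C\,n\,\delta\log(4/\delta).
$$
\item[(ii)] For every $0<\eps\le1/4$ there is a unit vector $G\in\cH$ with
$$
\cI(F,G)\ge\frac\eps2\quad\text{and}\quad\delta(F,G)^2\le\frac{5}{1-\kappa}\,\Lambda_F(\eps).
$$
\end{enumerate}
\end{theorem}

Part (i) says that every instability forces a bottleneck, and part (ii) says that every bottleneck produces an instability. Combining (i) with \eqref{eq:cheeger} gives a Cheeger-type estimate.

\begin{corollary}\label{cor:gap}
Every state $\rho$ satisfies $\cI\le Cn(1+\lambda_F^{-1})\,\delta\log(4/\delta)$.
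\end{corollary}

\begin{remark}
The power of $\delta$ here is optimal, and some dependence on $n$ is necessary. On $\C^n$ with $\phi=|z|^2$, take $F=1$, for which $\lambda_F=1/2$, and $\rho=(1-t)\,1\otimes1^*+\frac tn\sum_jz_j\otimes z_j^*$. Then $\cI=t$, while $Q_\rho/|F|^2=1+t(|z|^2/n-1)$ gives $\delta\le t/\sqrt n$.
\end{remark}

Consider tests that receive independent samples from $Q_\rho$. Let $N_F(\eps)$ be the least number of samples for which some test accepts with probability at least $2/3$ when $\rho=F\otimes F^*$, and rejects with probability at least $2/3$ whenever $\cI(F,\rho)\ge\eps$.

\begin{theorem}\label{thm:cert}
For every unit vector $F$ in a holomorphic measurement system of dimension $n$, and every $0<\eps\le1/8$,
$$
\frac{c\,(1-\kappa)}{\Lambda_F(2\eps)}\le N_F(\eps)\le\frac{C\,n^2}{\Lambda_F(c\eps)^2}\,\log^2\frac{4n}{\Lambda_F(c\eps)} .
$$
In particular, in the bosonic, qubit and fermionic examples, a family of pure states can be certified from $\mathrm{poly}(n/\eps)$ samples if and only if $1/\Lambda_F(\eps)\le\mathrm{poly}(n/\eps)$.
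\end{theorem}

For the Gabor transform and pure competitors, the power of $\delta$ in part (i) can be raised to match part (ii).

\begin{theorem}\label{thm:gabor}
Let $f,g\in L^2(\R^d)$ be unit vectors with Bargmann transforms $F,G$, and let $\delta=\||V_\varphi f|-|V_\varphi g|\|_{L^2(\R^{2d})}$. Then
\begin{equation}\label{eq:gabor}
\Lambda_F\big(c\,\cI(F,G)\big)\le C\,d\,\delta^2\log^{14}(4/\delta).
\end{equation}
Consequently $\inf_\alpha\|f-e^{i\alpha}g\|\le C\sqrt d\,(1+h_F^{-1})\,\delta\log^7(4/\delta)$.
\end{theorem}

Apart from logarithms, the only remaining gap between \eqref{eq:gabor} and Theorem \ref{thm:main}(ii) is the factor $d$. This gap is real.

\begin{theorem}\label{thm:sharp}
Let $0<\eps\le1/4$. For infinitely many $d$ there are unit vectors $F,G$ in the Gabor system of dimension $d$, and a number $\delta_0\in[d^{-C},d^{-c}]$, such that
$$
\cI(F,G)\ge\frac12,\qquad\delta(F,G)\le\delta_0,\qquad\Lambda_F(\eps)\ge\frac{c\,\eps^2}{(\log d)^{10}}\;d\,\delta_0^2 .
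$$
Hence \eqref{eq:gabor} is false with $d^{1-\eta}$ in place of $d$, for every $\eta>0$ and every power of the logarithm.
\end{theorem}

We note three limitations. The powers of the logarithms are not optimized. Theorem \ref{thm:sharp} concerns the profile, and we do not know whether $\sqrt d$ is also needed in the bound involving $h_F$. Theorem \ref{thm:cert} counts samples and makes no claim about running time.

\subsection{Relation to Earlier Work}
\subsubsection{Phase Retrieval}
The method of applying a Poincar\'e inequality to the quotient $G/F$ comes from Alaifari, Daubechies, Grohs and Yin \cite{ADGY} and from \cite{GR}, and it is our starting point. Estimates in other norms and for other windows appear in \cite{GRL2,Rathmair}.

Alaifari, Pineau, Taylor and Wellershoff \cite{APTW} showed that the Cheeger constant vanishes on a dense set of signals, because of small ripples far from the origin. This is one reason to use a profile, which ignores clusters of negligible mass. They also point out that the results of \cite{GR,GRmulti} bound the stability constant from one side only.

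Bertolini, de Dios Pont, Pineau, Ramos and Taylor \cite{BDPRT} proved $L^2$ Lipschitz stability at finite Hermite sums. Their estimate has no logarithmic loss, and its constant depends on the signal and on $d$. F\"uhr and Getter \cite{FG} introduced a kernel Cheeger constant for reproducing kernel spaces. It gives two-sided bounds on the stability constant over $\R$, and a lower bound over $\C$. To our knowledge, earlier connectivity bounds treat neither mixed competitors nor the dependence on the dimension.

\subsubsection{Certification}
Huang, Preskill and Soleimanifar \cite{HPS} showed that an $n$-qubit state can be certified by single-qubit measurements if a Markov chain for its distribution in the computational basis mixes rapidly. Theorem \ref{thm:cert} shows that for Haar-random local bases a condition of this type is both sufficient and necessary. With adaptive single-qubit measurements every pure state can be certified efficiently, while without adaptivity some cannot \cite{GHO}. For typical states there are copy-optimal nonadaptive tests \cite{CLS}. Efficient heterodyne tests are known for structured families, including the output states of boson sampling \cite{CGKM,UC}.

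\subsection{Plan of the Proof}
Put $h=(G_k/F)_k$, a meromorphic map into $\ell^2$. The data determine $|h|$. They therefore determine the pulled-back Fubini--Study form $\partial\bar\partial\log(1+|h|^2)$, as in Calabi's rigidity theorem \cite{Calabi}. The trace of this form dominates $|\partial h|^2/(1+|h|^2)^2$. We integrate it against $\mu$ and move both derivatives onto $|F|^2$, so that no derivative of the data is left.

The price is a moment bound for the logarithmic derivative of $F$. In \cite{GR} this derivative is controlled by counting zeros. We use Bochner's formula, which needs no coordinates and is linear in $n$. A random projection of a truncation of $h$ then gives a soft partition of small energy.

For the converse we multiply $F$ by a slowly varying phase and project back onto $\cH$. H\"ormander's estimate bounds the error. The same use of that estimate underlies the recent Poincar\'e inequalities for the Ginibre gas \cite{Chafai,Suzuki}.

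\subsection{Outline and Notation}
Section \ref{sec:mixed} proves Theorem \ref{thm:main}(i). Section \ref{sec:converse} proves Theorem \ref{thm:main}(ii) and Theorem \ref{thm:cert}. Sections \ref{sec:gabor} and \ref{sec:sharp} prove Theorems \ref{thm:gabor} and \ref{thm:sharp}.

Norms of tensors refer to the K\"ahler metric, and $\Box=\phi^{j\bar k}\partial_j\bar\partial_k$. Thus $\int u\,\Box v=-\re\int\langle\partial u,\partial v\rangle$ for real $u,v$ when $u$ has compact support. We write $D$ for the $(1,0)$ part of the Chern connection $\nabla$. We also put
$$
p=|F|,\qquad\Omega=\{p>0\},\qquad\alpha=DF/F=\partial\log p^2,\qquad w=|\alpha|^2 .
$$
The complement of $\Omega$ has volume zero.

\section{A Stability Estimate for Mixed States}\label{sec:mixed}

\subsection{Moments of the Logarithmic Derivative}
By completeness there are compactly supported Lipschitz functions $\eta_m:M\to[0,1]$ with $\eta_m\uparrow1$ and $|\partial\eta_m|\le1/m$. In the flat case, the first identity of the next lemma is due to Carlen \cite{Carlen}.

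\begin{lemma}\label{lem:bochner}
Every $F\in\cH$ satisfies $\|DF\|^2=n\|F\|^2$ and $\|D^2F\|^2\le3n^2\|F\|^2$.
\end{lemma}

\begin{proof}
We have $\nabla_{\bar k}F=0$, and hence $\nabla_{\bar k}\nabla_jF=-\phi_{j\bar k}F$. Commuting derivatives once more gives the Bochner formulas
\begin{align}
\Box|F|^2&=|DF|^2-n|F|^2,\label{eq:B1}\\
\Box|DF|^2&=|D^2F|^2+n|F|^2-(n+2)|DF|^2+\Ric(DF,DF).\label{eq:B2}
\end{align}
Integrate \eqref{eq:B1} against $\eta_m^2$. Since $|\partial|F|^2|=|F||DF|$, we get
$$
\big|\|\eta_mDF\|^2-n\|\eta_mF\|^2\big|\le\tfrac2m\|\eta_mDF\|\,\|F\| .
$$
So $\|\eta_mDF\|$ is bounded, and letting $m\to\infty$ proves the first claim. Next, $|\partial|DF|^2|\le|DF|(|D^2F|+|F|)$, so \eqref{eq:B2} gives
$$
\|\eta_mD^2F\|^2\le(n+3)\|DF\|^2-n\|\eta_mF\|^2+\tfrac2m\|DF\|\big(\|\eta_mD^2F\|+\|F\|\big).
$$
In the limit, $\|D^2F\|^2\le(n^2+2n)\|F\|^2$.
\end{proof}

From now on $\|F\|=1$. To handle the zeros of $F$, put $\chi_m=\eta_m\min\{1,(mp-1)_+\}$. These functions are Lipschitz, have compact support in $\Omega$, and tend to $1$ on $\Omega$. Since $|\partial p|=|DF|/2$,
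\begin{equation}\label{eq:cutoff}
\cE(\chi_m)\le\frac2{m^2}+2\int_{\{0<p\le2/m\}}|DF|^2\longrightarrow0 .
\end{equation}
By \eqref{eq:B1}, $\Box p^2=(w-n)p^2$. Testing this against $\chi_mu$ and using \eqref{eq:cutoff}, we obtain
\begin{equation}\label{eq:ibp}
\int u\,(w-n)\,d\mu=-\re\int\langle\partial u,\alpha\rangle\,d\mu .
\end{equation}
This holds for every real, locally Lipschitz $u$ on $\Omega$ for which $u$, $u^2w$ and $\langle\partial u,\alpha\rangle$ are $\mu$-integrable.

Near a simple zero of $F$ the function $w$ just fails to belong to $L^2(\mu)$. All lower moments, however, are bounded independently of $F$. The proof is an integration by parts in the spirit of Lions and Villani \cite{LV}.

\begin{proposition}\label{prop:score}
For $1<r<2$ we have $\|w\|_{L^r(\mu)}\le4n/(2-r)$.
\end{proposition}

\begin{proof}
On $\Omega$ we have $D\alpha=D^2F/F-\alpha\otimes\alpha$ and $\nabla_{\bar k}\alpha_j=-\phi_{j\bar k}$. Therefore
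$$
\langle\partial w,\alpha\rangle=\langle D^2F/F,\alpha\otimes\alpha\rangle-w^2-w .
$$
Let $a=r-1$ and $T>1$, and take $u=\theta(w)$ with $\theta(t)=\min\{1+t,T\}^a$. Since $0\le(1+t)\theta'(t)\le a\theta(t)$,
$$
|\langle\partial u,\alpha\rangle|\le a\,u\,\big(|D^2F|/p+w\big)\quad\text{a.e.}
$$
The function $u$ is bounded, so \eqref{eq:ibp} applies. Together with Lemma \ref{lem:bochner} it yields
$$
(1-a)\int uw\,d\mu\le n\int u\,d\mu+\int u\,\frac{|D^2F|}{p}\,d\mu\le3n\|u\|_{L^2(\mu)} .
$$
Put $A=\int u^{r/a}d\mu<\infty$. Then $A\le\int u(1+w)\,d\mu$. Also $\|u\|_{L^2(\mu)}\le A^{a/r}$, because $r/a\ge2$. Hence $(1-a)A\le4nA^{a/r}$, that is, $A^{1/r}\le4n/(2-r)$. Let $T\to\infty$.
\end{proof}

\subsection{Bounding the Phase Energy}
Fix a state $\rho$, and write $G=(G_k)_k$, $q=\sqrt{Q_\rho}$, $h=G/F$ and $s=|h|^2=q^2/p^2$. The map $h:\Omega\to\ell^2$ is holomorphic. Since $\int|h|^2d\mu=1$ and $\int h_k\,d\mu=\langle G_k,F\rangle$,
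\begin{equation}\label{eq:dictionary}
\cI=\Var_\mu h,\qquad\delta^2=\int(\sqrt s-1)^2d\mu .
\end{equation}
We define the \emph{phase energy}
$$
\cJ:=\int\frac{|\partial h|^2}{(1+|h|^2)^2}\,d\mu .
$$

\begin{proposition}\label{prop:energy}
We have $\cJ\le Cn\,\delta\log(4/\delta)$.
\end{proposition}

\begin{proof}
Let $\psi=\log\frac{1+s}2$. By the Cauchy--Schwarz inequality,
$$
\Box\psi=\frac{|\partial h|^2}{1+s}-\frac{|\langle\partial h,h\rangle_{\ell^2}|^2}{(1+s)^2}\ge\frac{|\partial h|^2}{(1+s)^2}.
$$
We have $\partial\psi=\partial\log(p^2+q^2)-\alpha$, so $p|\partial\psi|\le2(|DF|^2+|DG|^2)^{1/2}$. Lemma \ref{lem:bochner} then shows that $\partial\psi\in L^2(\mu)$. Now
$$
\int\chi_m\Box\psi\,d\mu=-\re\int\chi_m\langle\partial\psi,\alpha\rangle\,d\mu-\re\int\langle\partial\psi,\partial\chi_m\rangle\,d\mu .
$$
Fatou's lemma and \eqref{eq:cutoff} give $\cJ\le-\re\int\langle\partial\psi,\alpha\rangle\,d\mu$.

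For each $t\ge2$ we have the elementary bound $|\psi|^t\le C_t(\sqrt s-1)^2$, with $C_t\le C$ for $t\le3$. Thus $\psi$ has moments of all orders. Since $w\in L^{3/2}(\mu)$, we may use $u=\psi$ in \eqref{eq:ibp}, and so
$$
\cJ\le\int\psi\,(w-n)\,d\mu .
$$
If $\delta=0$, then $\psi=0$ and we are done. Otherwise let $t=2+1/\log(4/\delta)\in(2,3)$, and let $r$ be the conjugate exponent. Then $\|\psi\|_{L^t(\mu)}\le C\delta^{2/t}\le C\delta$. Moreover $2-r\ge(t-2)/2$, so Proposition \ref{prop:score} gives $\|w-n\|_{L^r(\mu)}\le Cn\log(4/\delta)$. H\"older's inequality completes the proof.
\end{proof}

\subsection{From the Phase Energy to a Partition}

\begin{proposition}\label{prop:cut}
We have $\Lambda_F(c\,\cI)\le C(\delta^2+\cJ)$.
\end{proposition}

\begin{proof}
If $\cI\le16\delta^2$, the claim follows from $\Lambda_F(\eps)\le\eps$. Assume therefore that $\cI>16\delta^2$.

\emph{Step 1 (Truncation).} Let $V=2h/(1+s)$. Then $|V|\le1$ and $|h-V|\le2|\sqrt s-1|$. By \eqref{eq:dictionary},
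$$
\Var_\mu V\ge(\sqrt\cI-2\delta)^2\ge\cI/4 .
$$
Differentiation gives $|\partial V|\le4|\partial h|/(1+s)$ and $|\bar\partial V|\le2|\partial h|/(1+s)$. Hence the energies of the real coordinates of $V$ sum to at most $10\cJ$.

Multiply $V$ by $\chi_m$ and keep finitely many real coordinates. For every large $m$ this produces a Lipschitz map $X:M\to\R^l$ with
$$
|X|\le1,\qquad\Var_\mu X\ge\cI/8,\qquad\cE(X):=\sum_j\cE(X_j)\le20\cJ+2\cE(\chi_m).
$$

\emph{Step 2 (Random projection).} Let $g$ be a standard Gaussian vector in $\R^l$, let $\vartheta$ be an independent uniform angle, and put
$$
v=\tfrac12\big(1+\sin(g\cdot X+\vartheta)\big).
$$
Since $|X(x)-X(y)|\le2$,
$$
\E\,(v(x)-v(y))^2=\tfrac14\big(1-e^{-|X(x)-X(y)|^2/2}\big)\ge\tfrac1{20}|X(x)-X(y)|^2 .
$$
Thus $\E\Var_\mu v\ge\frac1{20}\Var_\mu X$. On the other hand, $\Var_\mu v\le\Var_\mu(g\cdot X)$. The right side is a nonnegative quadratic form in $g$ whose second moment is at most $3(\Var_\mu X)^2$. By the Paley--Zygmund inequality, $\Var_\mu v\ge\frac1{40}\Var_\mu X$ with probability at least $c$.

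Finally, $\E\,\cE(v)\le\cE(X)$. By Markov's inequality, some realization satisfies both $\Var_\mu v\ge\cI/320$ and $\cE(v)\le C\cE(X)$. Now let $m\to\infty$.
\end{proof}

Propositions \ref{prop:energy} and \ref{prop:cut} prove Theorem \ref{thm:main}(i).

\section{From Bottlenecks to Instabilities, and Certification}\label{sec:converse}

\subsection{The Converse}
Let $\Pi$ be the orthogonal projection onto $\cH$. We use H\"ormander's estimate on complete K\"ahler manifolds in the following form: every section $u$ of $L$ with $u,\bar\partial u\in L^2$ satisfies
\begin{equation}\label{eq:hormander}
\|u-\Pi u\|^2\le(1-\kappa)^{-1}\|\bar\partial u\|^2 .
\end{equation}
This is \cite[Chapter VIII, Theorem 6.1]{Demailly}, applied to $(n,1)$-forms with values in $L\otimes K_M^{-1}$. The curvature of that bundle is at least $(1-\kappa)\phi_{j\bar k}$.

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
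Put $\lambda=\Lambda_F(\eps)/(1-\kappa)$. If $\lambda\ge\eps/5$, take any unit vector $G$ with $\langle G,F\rangle=\sqrt{1-\eps/2}$. Then $\delta^2\le\|F-G\|^2\le\eps\le5\lambda$.

If $\lambda<\eps/5$, choose $v:M\to[0,1]$ with $\Var_\mu v\ge\eps$ and $\cE(v)\le2\Lambda_F(\eps)$. Let $u=e^{iv}F$ and $\tau=\|u-\Pi u\|^2$. By \eqref{eq:hormander}, $\tau\le2\lambda\le0.4\,\eps$. The unit vector $G=\Pi u/\sqrt{1-\tau}$ satisfies
$$
\delta^2\le\|G-u\|^2=2-2\sqrt{1-\tau}\le4\lambda .
$$
For $a,b\in[0,1]$ we have $|e^{ia}-e^{ib}|^2\ge0.9(a-b)^2$, so $\Var_\mu e^{iv}\ge0.9\,\eps$. Since $\langle\Pi u,F\rangle=\int e^{iv}d\mu$,
$$
\cI(F,G)=\frac{\Var_\mu e^{iv}-\tau}{1-\tau}\ge\frac\eps2 .
$$
\end{proof}

\subsection{The Number of Samples}
We use Le Cam's testing theorem \cite[Section 16.4]{LeCam}. Let $Q_0$ be a probability density, and let $\mathcal Q$ be a convex set of probability densities. For testing $Q_0$ against $\mathcal Q$ from $N$ independent samples, the infimum over tests of the worst-case sum of the two error probabilities is at most $\sup_{Q\in\mathcal Q}\big(\int\sqrt{Q_0Q}\big)^N$. In our setting $\int|F|\sqrt{Q_\rho}=1-\delta^2/2$.

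\begin{proof}[Proof of Theorem \ref{thm:cert}]
Infidelity is affine in $\rho$, so $\mathcal Q=\{Q_\rho:\cI(F,\rho)\ge\eps\}$ is convex. Let $\Lambda=\Lambda_F(c\eps)$. By Theorem \ref{thm:main}(i), each such $\rho$ satisfies $\Lambda\le Cn\delta\log(4/\delta)\le Cn\sqrt\delta$. Hence $\log(4/\delta)\le C\log(4n/\Lambda)$, and then
$$
\delta\ge\delta_*:=\frac{c\,\Lambda}{n\log(4n/\Lambda)} .
$$
Le Cam's theorem gives $N_F(\eps)\le C\delta_*^{-2}$.

For the lower bound, apply Theorem \ref{thm:main}(ii) with $2\eps$ to obtain $G$. The laws of $N$ samples from $|F|^2$ and from $|G|^2$ have squared total variation distance at most $1-(1-\delta^2/2)^{2N}\le N\delta^2$. A successful test requires distance at least $1/3$. Therefore $N\ge1/(9\delta^2)\ge(1-\kappa)/(45\Lambda_F(2\eps))$.
\end{proof}

\begin{remark}\label{rem:gap}
Let $H$ be a qubit Hamiltonian that is a sum of $m$ terms of norm at most one, each acting on at most $k$ qubits. Suppose that $F$ is its unique ground state, with spectral gap $\Delta$. The classical shadow formula \cite{HKP} gives $\tr(H\rho)=\int b\,Q_\rho$, where $b(z)=\tr\big(H\bigotimes_j(3P_{z_j}-I)\big)$ and $P_{z_j}$ projects onto the $j$th outcome. In particular $|b|\le3^km$. The vector $G$ of Theorem \ref{thm:main}(ii) therefore satisfies $\Delta\eps/2\le2\cdot3^km\,\delta$, and so
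$$
\Lambda_F(\eps)\ge c\,\big(\Delta\eps/(3^km)\big)^2 .
$$
\end{remark}

\section{Gabor Phase Retrieval in Dimension $d$}\label{sec:gabor}
In this section and the next we rescale so that $\phi=|z|^2$. Sections are then entire functions, $|\cdot|$ is the ordinary modulus, and norms refer to the standard complex Gaussian measure $\gamma$. Let $B_r$ be the disc of radius $r$ about $0\in\C$.

\subsection{Finding a Local Phase Factor}
Even on a small disc, $|P|\approx|R|$ does not imply that $R$ is close to a single multiple of $P$, because $|P|$ may have bottlenecks at small scales. We avoid this by transporting the phase along a level curve of $|P|$, on which there is no bottleneck.

We use Pommerenke's inequality \cite{Pommerenke}. If $K\subset\C$ is a continuum of diameter at least one and $A$ is a polynomial of degree at most $N$, then $\max_K|A'|\le2eN^2\max_K|A|$. Iterating this and using Taylor's formula gives
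\begin{equation}\label{eq:markov}
|A|+N^{-2}|A'|\le C\max_K|A|\quad\text{on the $N^{-2}$-neighbourhood of }K .
\end{equation}

\begin{lemma}\label{lem:local}
Let $P,R$ be polynomials of degree at most $N\ge1$, and let $\sigma=\||P|-|R|\|_{L^2(B_2)}$, taken with respect to area. There is $a\in\C$ with $|a|\le2$ such that
$$
|(R-aP)(0)|\le CN^5\sigma,\qquad|(R-aP)'(0)|\le CN^7\sigma .
$$
\end{lemma}

\begin{proof}
By approximation we may assume that $P$ is not constant.

\emph{Step 1 (Choice of a level curve).} Let $t$ be the least number for which $\{|P|\le t\}\cap\overline{B_1}$ contains a continuum $K$ joining $0$ to $\partial B_1$. It exists by compactness, and $t>0$. If $|P(0)|=t$, put $\Gamma=\{0\}$.

Otherwise let $O$ be the component of $\{|P|<t\}$ that contains $0$, and put $\Gamma=\partial O$. Minimality of $t$ forces $O\subset B_1$, so we may enlarge $K$ to contain $\overline O$. By the maximum principle $O$ is simply connected, and hence $\Gamma$ is connected. The real algebraic curve $\{|P|=t\}$ meets each line in at most $2N$ points. By Crofton's formula, any two points of $\Gamma$ are joined within $\Gamma$ by an arc of length at most $CN$.

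\emph{Step 2 (Large $\sigma$).} Let $r=N^{-2}$ and $T=\max\{t,\max_K|R|\}$. By \eqref{eq:markov}, $|P'|+|R'|\le CT/r$ on the $r$-neighbourhood of $K$. Suppose that $||P|-|R||>T/10$ at some point within distance $r/2$ of $K$. Then $||P|-|R||>T/20$ on a disc of radius $cr$, so $\sigma\ge crT$. In this case $a=0$ works.

\emph{Step 3 (Small $\sigma$).} In the remaining case $T\le t+T/10$, so $T\le10t/9$. Let $\zeta\in\Gamma$. On a disc of radius $cr$ about $\zeta$ we have $|P|\ge t/2$ and $|R|\ge t/3$. On that disc $\log|R/P|$ is harmonic, and its absolute value is at most $3||P|-|R||/t$. The interior gradient estimate for harmonic functions shows that $h=R/P$ satisfies
$$
|h(\zeta)|\le10/9,\qquad|h'(\zeta)|\le Cr^{-2}\sigma/t=CN^4\sigma/t .
$$
Let $a$ be a value of $h$ on $\Gamma$. By Step 1, $|h-a|\le CN^5\sigma/t$ on $\Gamma$. Hence, on $\Gamma$,
$$
|R-aP|\le CN^5\sigma,\qquad|(R-aP)'|=|h'P+(h-a)P'|\le CN^7\sigma .
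$$
Either $\Gamma=\{0\}$, or the maximum principle on $O$ transfers these bounds to $0$.
\end{proof}

\subsection{Assembling the Estimate}
The next inequality is linear in squared norms, so it can be integrated over the remaining variables without loss.

\begin{proposition}\label{prop:line}
For entire functions $F,G\in L^2(\C,\gamma)$ and every integer $N\ge1$,
$$
\int\frac{|FG'-GF'|^2}{|F|^2+|G|^2}\,d\gamma\le CN^{14}\Big(\||F|-|G|\|^2+4^{-N}\big(\|F\|^2+\|G\|^2\big)\Big).
$$
\end{proposition}

\begin{proof}
We may assume that $F$ and $G$ are not both zero. With integrals taken with respect to area, put $\sigma=\||F|-|G|\|_{L^2(B_3)}$ and $A^2=\int_{B_{12}}(|F|^2+|G|^2)$. We claim that
\begin{equation}\label{eq:disc}
\int_{B_1}\frac{|FG'-GF'|^2}{|F|^2+|G|^2}\le CN^{14}(\sigma^2+4^{-N}A^2).
\end{equation}
The Taylor polynomials of degree $N$ approximate $F$ and $G$ in $C^1(B_3)$ to within $C2^{-N}A$. Fix $z\in B_1$ and apply Lemma \ref{lem:local} to these polynomials, centred at $z$. We obtain $a$ with $|a|\le2$ such that $H=G-aF$ satisfies
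$$
|H(z)|\le m,\qquad|H'(z)|\le N^2m,\qquad m:=CN^5(\sigma+2^{-N}A).
$$
Now $FG'-GF'=FH'-HF'$ and $|F|^2+|H|^2\le C(|F|^2+|G|^2)$. The function $x\mapsto x/(|F|^2+x)$ is nondecreasing, so at the point $z$
$$
\frac{|FG'-GF'|^2}{|F|^2+|G|^2}\le2N^4m^2+Cm^2\frac{|F'|^2}{|F|^2+m^2}.
$$
This bound no longer involves $a$.

The function $U=\log(1+|F|^2/m^2)$ is nonnegative and subharmonic, and $U\le CN$ on $B_2$. Furthermore
$$
\frac{|F'|^2}{|F|^2+m^2}=|\partial U|^2+\partial\bar\partial U\le\partial\bar\partial\big(U+U^2/2\big).
$$
Testing against a fixed smooth cutoff supported in $B_2$ shows that the integral of the left side over $B_1$ is at most $CN^2$. This proves \eqref{eq:disc}.

The Gaussian weight is comparable to $1$ on $B_{12}$, so it may be inserted in all three integrals of \eqref{eq:disc}. The shift $F\mapsto F(z+z_0)e^{-\bar z_0z-|z_0|^2/2}$, applied to both $F$ and $G$, translates the three weighted integrands. Hence the weighted inequality holds on discs about every $z_0$. Integrate it over $z_0\in\C$.
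\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gabor}]
Since $\partial_jh=(F\partial_jG-G\partial_jF)/F^2$,
$$
\cJ\le\sum_{j=1}^d\int_{\C^d}\frac{|F\partial_jG-G\partial_jF|^2}{|F|^2+|G|^2}\,d\gamma .
$$
Apply Proposition \ref{prop:line} in the variable $z_j$ and integrate over the other variables. This gives $\cJ\le CdN^{14}(\delta^2+4^{-N})$. Take $N=\lceil2\log(4/\delta)\rceil$, or let $N\to\infty$ if $\delta=0$. Proposition \ref{prop:cut} now yields \eqref{eq:gabor}. The last assertion follows from \eqref{eq:cheeger}.
\end{proof}

\section{The Dimensional Factor is Necessary}\label{sec:sharp}
We start from the two-cluster polynomials $\Phi_\pm(\zeta)=\zeta_1^N\pm\zeta_2^N$ on $\C^2$, known in optics as NOON states, and substitute two random $k$-linear forms into them. The overlap of the two clusters stays of size $2^{-N}$. However, each of the $k$ blocks of variables now provides its own passage between the clusters, and the capacities of these passages add up.

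\subsection{The Bottleneck in One Block}
Let $\sigma$ be the uniform probability measure on the unit sphere $S^3\subset\C^2$. Write $\Phi=\Phi_+$, and let $\nu$ be the probability measure $\frac{N+1}2|\Phi|^2\sigma$.

\begin{lemma}\label{lem:noon}
For large $N$ and Lipschitz $u:S^3\to[0,1]$,
$$
\int\Big|u-\int u\,d\nu\Big|\,d\nu\le CN^{5/2}2^{N/2}\|\nabla u\|_{L^2(\nu)}+C/N .
$$
\end{lemma}

\begin{proof}
Let $\tau=N^{-2}2^{-N/2}$, $\eta=\min\{1,|\Phi|/\tau\}$ and $Z=\{|\Phi|<\tau\}$. Suppose that $\theta\in Z$ and, say, $|\theta_1|\ge|\theta_2|$. Then $t=\theta_2/\theta_1$ satisfies $|1+t^N|<N^{-2}$, so $t$ lies within $CN^{-3}$ of an $N$th root of $-1$.

Under $\sigma$ the variable $t$ has a bounded planar density, so $\sigma(Z)\le CN^{-5}$. On $Z$ we also have $|\nabla\Phi|\le CN2^{-N/2}$, and hence $|\nabla\eta|\le CN^3$. It follows that
$$
\int|\nabla(\eta u)|\,d\sigma\le\frac1\tau\int|\Phi||\nabla u|\,d\sigma+\frac C{N^2}\le\frac{C}{\tau\sqrt N}\|\nabla u\|_{L^2(\nu)}+\frac C{N^2}.
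$$
Apply the $L^1$ Poincar\'e inequality for $\sigma$ to $\eta u$. Since $u=\eta u$ off $Z$ and $\nu\le N\sigma$, we get the asserted bound for $\int|u-u_0|\,d\nu$, where $u_0=\int\eta u\,d\sigma$. Replacing $u_0$ by $\int u\,d\nu$ costs at most a factor two.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}
Let $N$ be large and put
$$
b=N^4,\qquad k=2^{\lfloor N/10\rfloor},\qquad d=kb .
$$
Then $N$ is comparable to $\log d$. Write $z=(z_1,\dots,z_k)\in(\C^b)^k$. Let $T=(T_1,T_2)$ be a pair of $k$-linear forms whose coefficients are independent standard complex Gaussians. For fixed $z$, the vector $\xi(z)=T(z)/\prod_j|z_j|$ is standard Gaussian in $\C^2$.

Let $a=b(b+1)\cdots(b+N-1)\in[b^N,2b^N]$, and let $\beta_0$ be the probability measure $a^{-1}|y|^{2N}\gamma(dy)$ on $\C^b$. Define $F_\pm=(2N!\,a^k)^{-1/2}\Phi_\pm(T)$, so that
\begin{equation}\label{eq:law}
|F_\pm|^2d\gamma=\frac{|\Phi_\pm(\xi)|^2}{2N!}\,d\beta_0^{\otimes k}.
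\end{equation}

\emph{Step 1 (The pair is unstable).} We have $||\Phi_+(\xi)|-|\Phi_-(\xi)||\le2\min_l|\xi_l|^N$, and $\min_l|\xi_l|^2$ is exponentially distributed with mean $1/2$. Hence $\E\||F_+|-|F_-|\|^2\le2^{1-N}$.

Put $A_l=\frac1{N!}\int|\xi_l|^{2N}d\beta_0^{\otimes k}$, so that $\E A_l=1$. For standard complex Gaussians $\xi,\xi'$ with correlation $\varrho$, Wick's formula gives
$$
\E|\xi\xi'|^{2N}=N!^2\sum_{j=0}^N\binom Nj^2|\varrho|^{2j}.
$$
The squared modulus of the correlation of $\xi_l(z)$ and $\xi_l(z')$ has mean $b^{-k}$ over independent $z,z'$. Thus $\Var A_l\le4^Nb^{-k}\to0$. Also $\frac1{N!}\E|\xi_1\xi_2|^N=\Gamma(N/2+1)^2/N!\to0$. Therefore $\|F_\pm\|\to1$ and $\langle F_+,F_-\rangle\to0$ in probability.

With probability at least $1/2$, the unit vectors $F=F_+/\|F_+\|$ and $G=F_-/\|F_-\|$ therefore satisfy
\begin{equation}\label{eq:pair}
\tfrac12\le\|F_+\|\le2,\qquad\cI(F,G)\ge\tfrac12,\qquad\delta(F,G)\le\delta_0:=C2^{-N/2}.
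\end{equation}

\emph{Step 2 (Most fibres look alike).} Fix a block $i$, and write $y=z_i$, $x=(z_j)_{j\ne i}$ and $\beta=\beta_0^{\otimes(k-1)}$. Define the $2\times b$ matrix $\ell(x)$ by
$$
T(x,y)=\sqrt b\,\Big(\prod_{j\ne i}|z_j|\Big)\,\ell(x)y .
$$
For fixed $x$ its entries are independent complex Gaussians of variance $1/b$, and
$$
d\mu_0:=|F_+|^2d\gamma=\frac{b^N}{2N!\,a}|\Phi(\ell(x)y)|^2\,\beta(dx)\,\gamma(dy).
$$
Let $S=\ell\ell^*$ and $Z_i=\{x:\|S(x)-I\|>1/N\}$. By Bernstein's inequality, a fixed $x$ lies in $Z_i$ with probability at most $Ce^{-cb/N^2}=Ce^{-cN^2}$. From \eqref{eq:law}, the Cauchy--Schwarz inequality and $\E|\Phi(\xi)|^4\le16\cdot4^NN!^2$, we get $\E\mu_0(Z_i\times\C^b)\le C2^Ne^{-cN^2}$.

Differentiating $z_j/|z_j|$ shows that $\E|\nabla\ell(x)|^2\le4b\sum_{j\ne i}|z_j|^{-2}$. Consequently $\E\int(1+|x|^2)|\nabla\ell|^2d\beta\le Cd^2$. By Markov's inequality and a union bound, we can fix $T$ so that \eqref{eq:pair} holds and, for every $i$,
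\begin{equation}\label{eq:good}
\beta(Z_i)+\mu_0(Z_i\times\C^b)\le e^{-cN^2},\qquad\int(1+|x|^2)|\nabla\ell|^2d\beta\le d^4 .
\end{equation}

\emph{Step 3 (A product model).} Let $v:\C^d\to[0,1]$ be locally Lipschitz with $\Var_\mu v\ge\eps$, and let $E=\int|\nabla v|^2d\mu_0$. This is comparable to $\cE(v)$. Choose a block $i$ with $\int|\nabla_iv|^2d\mu_0\le E/k$.

Take independent variables $x\sim\beta$, $y'\sim\gamma$ on $\C^b$, $\theta\sim\nu$, and $r>0$ with density proportional to $r^{2N+3}e^{-r^2}$. Write $\bE$ for their expectation, and put
$$
Y=r\,\frac{\ell^*S^{-1}\theta}{|S^{-1/2}\theta|}+(I-\ell^*S^{-1}\ell)\,y' .
$$
Under $\gamma(dy)$, the vector $\ell y$ is Gaussian with covariance $S$, and it is independent of the component of $y$ in $\ker\ell$. Use polar coordinates for $\ell y$ and the homogeneity of $\Phi$. Where $S$ is invertible, this shows that $\mu_0$ is the image under $(x,Y)$ of the product law weighted by
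$$
\frac{b^N}{a}\,(\det S)^{-1}\,|S^{-1/2}\theta|^{-2N-4}.
$$
This weight lies between $c$ and $C$ when $\|S-I\|\le2/N$.

Let $\chi(x)=\min\{1,(2-N\|S-I\|)_+\}$. Then $\chi=1$ off $Z_i$ and $|\nabla\chi|\le CN|\nabla\ell|1_{Z_i}$ almost everywhere. Put $U=\chi(x)\,v(x,Y)$ and $\omega=(x,r,y')$. By independence,
\begin{equation}\label{eq:split}
\bE|U-\bE U|\le\bE|U-\bE_\theta U|+\bE|U-\bE_\omega U| ,
\end{equation}
where a subscript names the variable that is averaged.

\emph{Step 4 (The variable $\theta$).} We have $|\nabla_\theta U|\le Cr\chi|\nabla_iv|$ and $\bE r^2=N+2$. Lemma \ref{lem:noon} and the Cauchy--Schwarz inequality give
$$
\bE|U-\bE_\theta U|\le CN^32^{N/2}\sqrt{E/k}+C/N .
$$

\emph{Step 5 (The other variables).} Gaussian measures, unit spheres and the uniformly log-concave laws $r^je^{-r^2}dr$ satisfy $L^1$ Poincar\'e inequalities with absolute constants. Apply these one variable at a time, using polar coordinates for each $z_j$. This gives
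$$
\bE|U-\bE_\omega U|\le Ck\,\bE\big[(1+|x|)\,|\nabla_\omega U|\big].
$$
The formula for $Y$ shows that
$$
|\nabla_\omega U|\le|\nabla\chi|+C\chi|\nabla v|\big(1+|\nabla\ell|(r+|y'|)\big).
$$
By the Cauchy--Schwarz inequality and \eqref{eq:good},
$$
\bE|U-\bE_\omega U|\le Ckd^{5/2}\sqrt E+CkNd^2e^{-cN^2}\le Cd^4\sqrt E+C/N .
$$

\emph{Step 6 (Conclusion).} For large $N$ we have $d^4\le N^{16}2^{0.4N}\le2^{N/2}k^{-1/2}$, so the bound of Step 4 dominates that of Step 5. Since $U=v(x,Y)$ off $Z_i$, it follows from \eqref{eq:good} and \eqref{eq:split} that
$$
\eps\le\int|v-\bE U|\,d\mu\le C\,\bE|U-\bE U|+Ce^{-cN^2}\le CN^32^{N/2}\sqrt{E/k}+C/N .
$$
Once $N\ge C/\eps$, this gives
$$
\cE(v)\ge c\,\eps^2k\,2^{-N}N^{-6}=c\,\eps^2d\,2^{-N}N^{-10}.
$$
The right side is smaller than $\eps$, so it is a lower bound for $\Lambda_F(\eps)$. Together with \eqref{eq:pair}, this proves the three inequalities of Theorem \ref{thm:sharp}. Its last assertion follows because $\delta^2\log^A(4/\delta)$ is increasing near $0$ for every $A$. \qed

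\begin{thebibliography}{99}

\bibitem{ADGY} R. Alaifari, I. Daubechies, P. Grohs, R. Yin, \emph{Stable phase retrieval in infinite dimensions}, Found. Comput. Math. 19 (2019).

\bibitem{AG} R. Alaifari, P. Grohs, \emph{Phase retrieval in the general setting of continuous frames for Banach spaces}, SIAM J. Math. Anal. 49 (2017).

\bibitem{APTW} R. Alaifari, B. Pineau, M. A. Taylor, M. Wellershoff, \emph{Cheeger's constant for the Gabor transform and ripples}, arXiv:2512.18058.

\bibitem{BDPRT} S. Bertolini, J. de Dios Pont, B. Pineau, J. P. G. Ramos, M. A. Taylor, \emph{$L^2$-stability for STFT phase retrieval}, arXiv:2605.20527.

\bibitem{CCD} J. Cahill, P. Casazza, I. Daubechies, \emph{Phase retrieval in infinite-dimensional Hilbert spaces}, Trans. Amer. Math. Soc. Ser. B 3 (2016).

\bibitem{Calabi} E. Calabi, \emph{Isometric imbedding of complex manifolds}, Ann. of Math. 58 (1953).

\bibitem{Carlen} E. Carlen, \emph{Some integral identities and inequalities for entire functions and their application to the coherent state transform}, J. Funct. Anal. 97 (1991).

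\bibitem{CGKM} U. Chabaud, F. Grosshans, E. Kashefi, D. Markham, \emph{Efficient verification of boson sampling}, Quantum 5 (2021), 578.

\bibitem{Chafai} D. Chafa\"i, \emph{An optimal Poincar\'e inequality for the complex Ginibre log-gas}, arXiv:2608.19358.

\bibitem{Cheeger} J. Cheeger, \emph{A lower bound for the smallest eigenvalue of the Laplacian}, in Problems in Analysis, Princeton University Press, 1970.

\bibitem{CLS} A. Coladangelo, J. Li, J. Slote, \emph{Robust quantum state certification and uncertainty principles for total influence}, arXiv:2607.27184.

\bibitem{Demailly} J.-P. Demailly, \emph{Complex Analytic and Differential Geometry}, Institut Fourier, 2012.

\bibitem{FG} H. F\"uhr, M. Getter, \emph{Cheeger bounds for stable phase retrieval in reproducing kernel Hilbert spaces}, arXiv:2512.24169.

\bibitem{GR} P. Grohs, M. Rathmair, \emph{Stable Gabor phase retrieval and spectral clustering}, Comm. Pure Appl. Math. 72 (2019), 981--1043.

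\bibitem{GRmulti} P. Grohs, M. Rathmair, \emph{Stable Gabor phase retrieval for multivariate functions}, J. Eur. Math. Soc. 24 (2022).

\bibitem{GRL2} P. Grohs, M. Rathmair, \emph{$L^2$-stability analysis for Gabor phase retrieval}, arXiv:2108.06154.

\bibitem{GHO} M. Gupta, W. He, R. O'Donnell, \emph{Few single-qubit measurements suffice to certify any quantum state}, STOC 2026.

\bibitem{HKP} H.-Y. Huang, R. Kueng, J. Preskill, \emph{Predicting many properties of a quantum system from very few measurements}, Nature Physics 16 (2020).

\bibitem{HPS} H.-Y. Huang, J. Preskill, M. Soleimanifar, \emph{Certifying almost all quantum states with few single-qubit measurements}, FOCS 2024.

\bibitem{LeCam} L. Le Cam, \emph{Asymptotic Methods in Statistical Decision Theory}, Springer, 1986.

\bibitem{LV} P.-L. Lions, C. Villani, \emph{R\'egularit\'e optimale de racines carr\'ees}, C. R. Acad. Sci. Paris 321 (1995).

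\bibitem{MW} S. Mallat, I. Waldspurger, \emph{Phase retrieval for the Cauchy wavelet transform}, J. Fourier Anal. Appl. 21 (2015), 1251--1309.

\bibitem{Pommerenke} Ch. Pommerenke, \emph{On the derivative of a polynomial}, Michigan Math. J. 6 (1959), 373--375.

\bibitem{Rathmair} M. Rathmair, \emph{Stable STFT phase retrieval and Poincar\'e inequalities}, arXiv:2407.00398.

\bibitem{RW} M. R\"ockner, F.-Y. Wang, \emph{Weak Poincar\'e inequalities and $L^2$-convergence rates of Markov semigroups}, J. Funct. Anal. 185 (2001).

\bibitem{Suzuki} K. Suzuki, \emph{Spectral gap for unlabelled Ginibre interacting Brownian motion}, arXiv:2608.17437.

\bibitem{UC} V. Upreti, U. Chabaud, \emph{An efficient quantum state verification framework and its application to bosonic systems}, arXiv:2411.04688.

\end{thebibliography}

\end{document}
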